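\documentclass[11pt]{amsart}
\usepackage[paper=a4paper,left=30mm,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title{A short proof of the rank one abelian Gross--Stark conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{conjecture}{Conjecture}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prp}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fL}{\mathfrak{L}}
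\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Eis}{\theta_{\mathrm{Eis}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\begin{abstract}
For a totally odd character $\chi$ of a totally real field, with $\chi(\fp)=1$ for some $\fp\mid p$, Gross predicted the derivative at $s=0$ of the $p$-adic $L$-function of $\chi\omega$. His formula is a theorem of Dasgupta--Darmon--Pollack and Ventullo. We give a short proof which uses no $\Lambda$-adic forms, constructs no cusp form, and has no division into cases. Artin reciprocity produces a Hecke operator which kills every eigenspace of classical Hilbert modular forms except that of one Eisenstein series. Gross's formula follows on applying this operator to a form close to a weight one Eisenstein series and taking constant terms at infinity. The argument is the same for every $p$ and in every rank.
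\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $F$ is a totally real field, $g=[F:\Q]$, and $p$ is any prime. We identify $\C$ with $\overline{\Q}_p$; this can be done compatibly with any given embeddings of $\overline{\Q}$ into the two fields. Let $\chi$ be a totally odd finite order character of $G_F=\Gal(\overline F/F)$, let $\fn$ be its conductor, and let $H$ be the fixed field of its kernel. Write $\varepsilon$ for the $p$-adic cyclotomic character and $\omega$ for the Teichm\"uller character. Frobenius elements are arithmetic.

For a finite set of places $\Sigma$, let $L_\Sigma(\chi,s)$ be the complex $L$-function without its Euler factors in $\Sigma$. Let $S$ consist of the places dividing $\fn p\infty$. The $p$-adic $L$-function $L_{p,S}(\chi\omega,s)$ of Deligne and Ribet \cite{DR} is analytic near $s=0$, and
\begin{equation}\label{interp}
L_{p,S}(\chi\omega,1-k)=L_S(\chi,1-k)\qquad\text{for $k\ge1$ with $k\equiv 1 \bmod 2(p-1)$.}
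\end{equation}

Suppose that $\chi(\fp)=1$ for some $\fp\mid p$, and let $\fp=\fp_1,\dots,\fp_r$ be all the primes above $p$ with this property. Choose a prime $\fP_j$ of $H$ above each $\fp_j$. Let $E/\Qp$ be a finite extension containing the values of $\chi$, and extend
\[
o_j=\ord_{\fP_j},\qquad \ell_j=\log_p\circ\,\Nm_{H_{\fP_j}/\Qp}\qquad(\log_p p=0)
\]
linearly to $H^\times\otimes E$. With $h$ the class number of $H$, write $\fP_i^h=(\pi_i)$ and put
\[
u_i=\sum_{\gamma\in\Gal(H/F)}\gamma\pi_i\otimes\chi(\gamma).
\]
The $\fp_j$ split completely in $H$, so $(o_j(u_i))$ is $h$ times the identity matrix. Gross's regulator is
\[
\mathscr{L}_{alg}(\chi)=\frac{\det(-\ell_j(u_i))}{\det(o_j(u_i))}=h^{-r}\det(-\ell_j(u_i)).
\]
When $r=1$, the element $u_1$ spans the $\chi^{-1}$-part of $\cO_{H,S}^\times\otimes E$, and this is the usual $\mathscr L$-invariant $-\ell_1(u_1)/o_1(u_1)$.\footnote{The minus sign is that of \cite{DDP} and \cite[\S1.1]{DKV}. It is missing from the displayed definition in the arXiv version of \cite{Ve}.} The prediction of Gross \cite{Gr} for the first derivative is the following.

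\begin{conjecture}\label{conj}
Put $R=S\setminus\{\fp\}$.
\begin{enumerate}
\item[i.] When $L_R(\chi,0)$ vanishes, so does $L_{p,S}'(\chi\omega,0)$.
\item[ii.] Otherwise, $L_{p,S}'(\chi\omega,0)=\mathscr{L}_{alg}(\chi)L_R(\chi,0)$.
\end{enumerate}
\end{conjecture}

Gross settled the case $F=\Q$. Dasgupta, Darmon and Pollack \cite{DDP} proved part ii under Leopoldt's conjecture and a condition relating $\chi$ to $\chi^{-1}$, and Ventullo \cite{Ve} removed both hypotheses. For part i, he appeals to the Iwasawa Main Conjecture \cite{Wi90} or to the cocycle methods of \cite{CD,Sp}. The formula for general $r$ is due to Dasgupta, Kakde and Ventullo \cite{DKV}. The proofs in \cite{DDP,Ve,DKV} all build a cuspidal Hida family, which requires constant terms at cusps other than infinity. The unconditional ones then divide into cases, according to the primes above $p$ and the behaviour of the $p$-adic $L$-function of $\chi^{-1}\omega$. Betina, Dimitrov and Shih \cite{BDS} have since given a proof in rank one, for odd $p$, through the geometry of Hilbert eigenvarieties. The formula also follows from the deeper integral results of Dasgupta and Kakde \cite{DK23,DK24} in the cases these cover. The same authors \cite{DK18} have a short argument with theta series when $\chi$ is quadratic and $\fp$ is the only prime above $p$.

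Our aim is a simpler proof of the following statement.

\begin{thm}\label{main}
Conjecture \ref{conj} holds for all $F$, $p$ and $\chi$. More precisely, with $R_0=S\setminus\{\fp_1,\dots,\fp_r\}$,
\begin{equation}\label{expansion}
L_{p,S}(\chi\omega,s)=\mathscr{L}_{alg}(\chi)\,L_{R_0}(\chi,0)\,s^r+O(s^{r+1}).
\end{equation}
\end{thm}

Since $\chi$ is totally odd, $L(\chi,0)\neq0$, and so $L_R(\chi,0)=0$ exactly when $r\geq2$. Thus \eqref{expansion} gives part i when $r\ge2$ and is part ii when $r=1$.

We work with classical forms of one weight $k$ at a time, where $k$ is $p$-adically close to $1$. Section 2 collects the standard facts that we use. In Section 3 we construct a Hecke operator $D$, essentially an $r\times r$ determinant, which kills all eigenspaces but that of the Eisenstein series $E_{k,S}$ (Theorem \ref{op}). In Section 4 we apply $D$ to a form $f$ close to the weight one series $E_{1,R_0}$. The eigenvalue of $D$ on $E_{k,S}$ gives the numerator of $\mathscr L_{alg}(\chi)$, and its action on $f$ gives the denominator. Computing the constant term of $Df$ in two ways then yields \eqref{expansion}.

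Many of the ingredients are borrowed. The module $B$ and its cocycle belong to Ribet's method \cite{Ri}, in the form used by Wiles \cite{Wi90}. The use of $E_{1,R_0}$, on which $U_\fp$ is not semisimple, comes from \cite{DDP}. Avoiding Leopoldt's conjecture by means of powers of a form congruent to $1$ comes from \cite{Ve}. Pairing the cocycle with the $u_i$ and taking a determinant is the idea of \cite{DKV}. Working in a single weight, and proving that a determinant vanishes by finding a kernel vector in the ordinary lines, follow the Fitting ideal computation of \cite{DK23}. What we add is to run the Galois argument first, on cusp forms and Eisenstein series together, and to read its outcome as an operator. This removes the cusp form and with it the case distinctions. It also makes Hida theory, the level one family of \cite[Theorem 2]{Ve}, and a separate treatment of part i unnecessary.

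\section{Classical Hilbert modular forms}

\subsection{Fourier coefficients}
Our conventions are those of \cite[\S2]{Sh} and \cite[\S2]{DK21}. Let $M_k(\fN,\chi)$ be the space of forms of parallel weight $k$, level $\fN$ and character $\chi$. For each narrow ideal class $\lambda$, with representative $\fc_\lambda$, a form $f$ has a normalized $q$-expansion
\[
c_\lambda(0,f)+\sum_{0\ll\beta\in\fc_\lambda}c(\beta\fc_\lambda^{-1},f)\,q^\beta .
\]
These expansions determine $f$ and respect products. The level will be divisible by $p$, and by \emph{Hecke operators} we mean only the $T_\fl$ for $\fl\nmid\fN$ and the $U_\fq$ for $\fq\mid p$. Together with the level raising maps $f\mapsto f|\fa$, they act by
\begin{equation}\label{hecke}
\begin{aligned}
c(\fm,T_\fl f)&=c(\fm\fl,f)+\chi(\fl)\Nm\fl^{k-1}c(\fm/\fl,f),\\
c(\fm,U_\fq f)&=c(\fm\fq,f),\qquad c(\fm,f|\fa)=c(\fm/\fa,f),
\end{aligned}
\end{equation}
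where coefficients at non-integral ideals are zero. The constant terms obey the corresponding formulas
\begin{align*}
c_\lambda(0,T_\fl f)&=c_{\lambda\fl^{-1}}(0,f)+\chi(\fl)\Nm\fl^{k-1}c_{\lambda\fl}(0,f),\\
c_\lambda(0,U_\fq f)&=c_{\lambda\fq^{-1}}(0,f),\qquad c_\lambda(0,f|\fa)=c_{\lambda\fa}(0,f).
\end{align*}
Define $c_0(f)$ to be $2^g$ times the average of the $c_\lambda(0,f)$ over $\lambda$. Then
\begin{equation}\label{const}
c_0(T_\fl f)=(1+\chi(\fl)\Nm\fl^{k-1})\,c_0(f),\qquad c_0(U_\fq f)=c_0(f|\fa)=c_0(f).
\end{equation}

We need one auxiliary form, which can be obtained from theta series or by lifting a power of the Hasse invariant. Its level does not matter to us.

\begin{prp}[Hida; see {\cite[Lemma 1.4.2]{Wi88}}, or {\cite[\S10.3]{Si}}]\label{V}
There is a form $V$ of some weight $w>0$, some level, and trivial character, whose $q$-expansions have coefficients in $\Zp$ and are all congruent to $1$ modulo $p$.
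\end{prp}

Replacing $V$ by a power, we assume that $2(p-1)\mid w$. We fix an ideal $\fN$ divisible by $\fn p$ and by the level of $V$. We enlarge $E$ to contain the values of all narrow ray class characters modulo $\fN$, and write $\cO$ for its ring of integers.

\subsection{Eisenstein series}
For odd $k\geq1$ there is an Eisenstein series $E_k=E_k(1,\chi)\in M_k(\fn,\chi)$ with $c(\fm,E_k)=\sum_{\fr\mid\fm}\chi(\fr)\Nm\fr^{k-1}$. Its constant terms are $2^{-g}L(\chi,1-k)\in E$, with an extra summand $2^{-g}\chi^{-1}(\fc_\lambda)L(\chi^{-1},0)$ if $k=1$ and $\fn=(1)$ \cite[\S4]{DK21}. The extra summand averages to zero, so $c_0(E_k)=L(\chi,1-k)$ in all cases.

For $R_0\subset\Sigma\subset S$, apply $f\mapsto f-\chi(\fq)\Nm\fq^{k-1}f|\fq$ to $E_k$ for each prime $\fq\in\Sigma$ not dividing $\fn$. The result is a form $E_{k,\Sigma}\in M_k(\fN,\chi)$ with
\begin{equation}\label{eis}
c(\fm,E_{k,\Sigma})=\sum_{\fr\mid\fm,\ (\fr,\Sigma)=1}\chi(\fr)\Nm\fr^{k-1},\qquad c_0(E_{k,\Sigma})=L_\Sigma(\chi,1-k).
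\end{equation}
By \eqref{hecke}, it has $T_\fl$-eigenvalue $1+\chi(\fl)\Nm\fl^{k-1}$ and is fixed by those $U_\fq$ with $\fq\in\Sigma$. In weight one, separating the $\fr$ according to whether $\fp_j$ divides them gives
\begin{equation}\label{jordan}
(U_{\fp_j}-1)E_{1,\Sigma}=E_{1,\Sigma\cup\{\fp_j\}}\qquad(\fp_j\notin\Sigma).
\end{equation}

\subsection{Ordinary forms and Galois representations}
Let $k\geq3$ be odd. Let $M_k^{ord}\subset M_k(\fN,\chi)$ be the sum of the generalized eigenspaces on which the eigenvalue of every $U_\fq$ is a $p$-adic unit.

\begin{lma}\label{ss}
The Hecke operators are simultaneously diagonalizable on $M_k^{ord}$. The eigenspace containing $E_{k,S}$ is spanned by forms $E_{k,S}|\fa$.
\end{lma}

\begin{proof}
By the theory of newforms (\cite{Mi}, and \cite[\S4]{DK21} for Eisenstein series), $M_k(\fN,\chi)=\bigoplus_\phi W_\phi$. Here $\phi$ runs over cuspidal newforms and Eisenstein series $E_k(\psi,\psi^{-1}\chi)$ attached to pairs of primitive characters, and $W_\phi$ is spanned by the $\phi|\fa$ of level dividing $\fN$. The $T_\fl$ act on $W_\phi$ by scalars, which determine $\phi$.

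For $\fq\mid p$, the Dirichlet series of $\phi|\fa$ has Euler factor $X^i/((1-\alpha X)(1-\beta X))$, where $X=\Nm\fq^{-s}$ and $i=\ord_\fq\fa$. The operator $U_\fq$ acts on this factor by $\sum a_lX^l\mapsto\sum a_{l+1}X^l$. As $\alpha\beta$ is $0$ or $\chi(\fq)\Nm\fq^{k-1}$, we may assume $\beta$ is not a unit. By partial fractions, $\alpha$ is the only possible unit eigenvalue, and if it is a unit its generalized eigenspace is spanned by $1/(1-\alpha X)$. Both assertions follow.
\end{proof}

\begin{prp}\label{galois}
To each system of Hecke eigenvalues $\theta$ in $M_k^{ord}$ is attached a continuous two-dimensional representation $\rho_\theta$ of $G_F$ over a finite extension of $E$, unramified outside $\fN\infty$, with the following properties.
\begin{enumerate}
\item[(a)] $\tr\rho_\theta(\Frob_\fl)=\theta(T_\fl)$ for $\fl\nmid\fN$, and $\det\rho_\theta=\chi\varepsilon^{k-1}$.
\item[(b)] For $\fq\mid p$, a decomposition group $G_\fq$ preserves a line, and acts on the quotient by the unramified character $\Frob_\fq\mapsto\theta(U_\fq)$.
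\item[(c)] If $\rho_\theta$ is reducible, then $\theta$ comes from $E_k(\psi,\psi^{-1}\chi)$ for a narrow ray class character $\psi$ modulo $\fN$, and $\rho_\theta\cong\psi\oplus\psi^{-1}\chi\varepsilon^{k-1}$.
\end{enumerate}
\end{prp}

For cusp forms, (a) and (b) are \cite[Theorems 1 and 2]{Wi88}, and $\rho_\theta$ is irreducible by Ribet's argument \cite[Proposition 3.1]{Ta}. For Eisenstein series we define $\rho_\theta$ by the formula in (c). Then (b) holds because ordinarity forces $\psi$ to be unramified at $\fq$, with $\theta(U_\fq)=\psi(\fq)$.

\section{An operator isolating the Eisenstein series}

From now on $n\geq1$ is an integer, and
\[
t=wp^n,\qquad k=1+t.
\]
For $x\in\Zp^\times$ we have
\begin{equation}\label{exp}
x^t=\exp(t\log_px)\equiv1+t\log_px\pmod{p^{2n}}.
\end{equation}
In particular $\varepsilon^t\equiv1\pmod{p^n}$. At the very end we let $n\to\infty$, so we keep track of which quantities are independent of $n$.

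\subsection{The Hecke algebra}
Let $M\subset M_k(\fN,\chi)$ consist of the forms whose $q$-expansions have coefficients in $\cO$. It is stable under the Hecke operators. It is finitely generated over $\cO$, because finitely many coefficients determine a form. The $\cO$-algebra $\widetilde\T$ generated by the Hecke operators on $M$ is therefore finite over $\cO$, and so is a product of local rings.

A nonzero multiple of $E_{k,S}$ lies in $M$, and its eigenvalues give a homomorphism $\Eis:\widetilde\T\to\cO$. Let $\T$ be the local factor of $\widetilde\T$ through which $\Eis$ factors. In $\T$ define the ideals
\[
J=\big(p^n,\ T_\fl-1-\chi(\fl):\fl\nmid\fN\big),\qquad I=J+\big(U_\fq-1:\fq\mid p\big).
\]
Then $\Eis(I)\subset p^n\cO$, so $I$ is a proper ideal and each $U_\fq$ is a unit of $\T$. Hence $\T M\subset M_k^{ord}$. By Lemma \ref{ss}, the systems of eigenvalues $\theta$ occurring in the span of $\T M$ embed $\T$ as a compact subring of $K=\prod_\theta E'$, where $E'/E$ is a finite extension over which all the $\rho_\theta$ are defined.

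Fix a complex conjugation $\iota\in G_F$. As $\det\rho_\theta(\iota)=-1$, we may choose bases so that
\[
\rho=(\rho_\theta)_\theta=\begin{pmatrix}a&b\\ *&d\end{pmatrix}:G_F\to GL_2(K)\quad\text{satisfies}\quad\rho(\iota)=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
By the Chebotarev density theorem, $\tr\rho-1-\chi$ takes values in the closed set $J$. Since $2a(\sigma)$ and $2d(\sigma)$ equal $\tr\rho(\sigma)\pm\tr\rho(\iota\sigma)$, they lie in $\T$, and
\begin{equation}\label{diag}
2a(\sigma)\equiv2,\qquad 2d(\sigma)\equiv2\chi(\sigma)\pmod J.
\end{equation}
(We carry the factor $2$ so as to include $p=2$.) For $\fq\mid p$, let $\eta_\fq:G_\fq\to1+I$ be the unramified character with $\Frob_\fq\mapsto U_\fq$.

Let $G_j=G_{\fp_j}\subset G_H$ be the decomposition group of a prime above $\fP_j$. By \eqref{diag} we have a function
\[
\delta_j=2d-2\eta_{\fp_j}:G_j\to I.
\]
We extend $b$ and $\delta_j$ linearly to the group ring $\T[G_j]$. Normalize the local Artin map $H_{\fP_j}^\times\to G_j^{ab}$ to send uniformizers to Frobenius elements. Choose lifts $\sigma_{ij\gamma}\in G_j$ of the images of the $\gamma\pi_i$, so that
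\begin{equation}\label{local}
\eta_{\fp_j}(\sigma_{ij\gamma})=U_{\fp_j}^{\,o_j(\gamma\pi_i)},\qquad\log_p\varepsilon(\sigma_{ij\gamma})=-\ell_j(\gamma\pi_i).
\end{equation}
The counterpart of $u_i$ in the group ring is
\[
z_{ij}=\sum_{\gamma\in\Gal(H/F)}\chi(\gamma)[\sigma_{ij\gamma}]\in\cO[G_j].
\]
The rest of this section proves the following.

\begin{thm}\label{op}
There are a nonzero $C\in\cO$, independent of $n$, and an element $D\in\T$ such that $\theta(D)=0$ for every $\theta\neq\Eis$, and
\[
D\equiv C\det\big(\delta_j(z_{ij})\big)_{1\le i,j\le r}\pmod{I^{r+1}}.
\]
\end{thm}

\subsection{The upper right entry}
Let $B\subset K$ be the $\T$-module generated by $b(G_F)$, and let $B_j$ be the submodule generated by $b(G_j)$.

\begin{lma}\label{gens}
The module $B$ is generated by $m$ elements, for some $m$ independent of $n$.
\end{lma}

\begin{proof}
On $G_H$ we have $\tr\rho\equiv2$ and $\det\rho\equiv1$ modulo $I$. So $G_H$ acts unipotently on the reduction of a stable lattice in each $\rho_\theta$, and $\rho(G_H)$ is a pro-$p$ group. Thus $\rho$ factors through $\Gal(H'/F)$, where $H'$ is the maximal pro-$p$ extension of $H$ unramified outside $\fN$. This group is independent of $n$. It is topologically finitely generated, because $H$ has only finitely many extensions of degree $p$ unramified outside $\fN$.

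Let $X_1,\dots,X_e$ be the images under $\rho$ of a fixed set of generators. The identities
\begin{gather*}
X^2=\tr(X)X-\det(X),\\
XY+YX=\tr(X)Y+\tr(Y)X+\tr(XY)-\tr(X)\tr(Y)
\end{gather*}
for $2\times2$ matrices show that the $\T$-span of the $2^e$ products $X_{i_1}\cdots X_{i_l}$, with $l\geq0$ and $i_1<\dots<i_l$, is a ring containing the $X_i^{\pm1}$. Being compact, it contains $\rho(G_F)$. Take $m=2^e$.
\end{proof}

\begin{lma}\label{cft}
There is an integer $\nu\geq1$, independent of $n$, such that
\[
\nu B\subset B_1+\dots+B_r+IB\qquad\text{and}\qquad\nu\sum_{j=1}^rb(z_{ij})\in IB\quad(1\le i\le r).
\]
\end{lma}

\begin{proof}
By Lemma \ref{gens}, $B/IB$ is a finite $p$-group and $\kappa=2b\bmod IB$ is a continuous map $G_F\to B/IB$. From $b(\sigma\tau)=a(\sigma)b(\tau)+b(\sigma)d(\tau)$ and \eqref{diag} we get
\[
\kappa(\sigma\tau)=\kappa(\tau)+\chi(\tau)\kappa(\sigma).
\]
So $\kappa$ is a homomorphism on $G_H$. The same identity, together with $\kappa(\iota)=0$, gives
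\begin{equation}\label{conjug}
\kappa(\sigma^{-1}\tau\sigma)=\chi(\sigma)\kappa(\tau),\qquad
\kappa(\iota\sigma^{-1}\iota\sigma)=2\kappa(\sigma)\qquad(\sigma\in G_F,\ \tau\in G_H).
\end{equation}

We next bound the ramification of $\kappa|_{G_H}$, which can only occur at primes dividing $\fN$. Let $\fq\mid p$ be different from all $\fp_j$, and pick $\sigma\in G_\fq$ with $\chi(\sigma)\neq1$. Put $\xi=\chi\varepsilon^t\eta_\fq^{-1}$, which is congruent to $\chi$ modulo $I$. For $\tau\in G_\fq$, Proposition \ref{galois}(b) gives $(\rho(\sigma)-\xi(\sigma))(\rho(\tau)-\eta_\fq(\tau))=0$. The upper right entry of this equation is
\[
(a(\sigma)-\xi(\sigma))\,b(\tau)+b(\sigma)\,(d(\tau)-\eta_\fq(\tau))=0.
\]
Doubling and reducing modulo $IB$, we find $(1-\chi(\sigma))\kappa(\tau)=0$ for $\tau\in G_\fq\cap G_H$. Note that $1-\chi(\sigma)$ divides $[H:F]$ in $\cO$. At a prime $\fL\nmid p$ of $H$, the image of inertia under $\kappa$ is a $p$-group quotient of the local units, so it is killed by $\Nm\fL-1$. Therefore, with
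\[
\nu_0=[H:F]\prod_{\fL\mid\fN,\ \fL\nmid p}(\Nm\fL-1),
\]
the homomorphism $\kappa_0=\nu_0\kappa|_{G_H}$ is unramified away from $\fp_1,\dots,\fp_r$. Put $\nu=4h\nu_0$.

Modulo the image of $\sum_jB_j$, the map $\kappa_0$ vanishes on each $G_j$, and by \eqref{conjug} on all conjugates of $G_j$. It is then unramified everywhere, as $H$ is totally complex, and hence killed by $h$. Since $\nu b(\sigma)$ reduces modulo $IB$ to $h\kappa_0(\iota\sigma^{-1}\iota\sigma)$, the first assertion follows.

By Artin reciprocity, the values of $\kappa_0$ on the local Artin symbols of $\pi_i$ sum to zero. Only the primes $\gamma^{-1}\fP_j$ contribute, since elsewhere $\pi_i$ is a unit and $\kappa_0$ is unramified. The symbol of $\pi_i$ at $\gamma^{-1}\fP_j$ is represented by $\tilde\gamma^{-1}\sigma_{ij\gamma}\tilde\gamma$, where $\tilde\gamma\in G_F$ lifts $\gamma$. So \eqref{conjug} gives $\sum_{j,\gamma}\chi(\gamma)\kappa_0(\sigma_{ij\gamma})=0$, which implies the second assertion.
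\end{proof}

\subsection{Construction of the operator}

\begin{proof}[Proof of Theorem \ref{op}]
The operator will be a product of three factors. The module $B'=B/\sum_jB_j$ has $m$ generators and satisfies $\nu B'\subset IB'$. The determinant trick gives $D_1\in\T$ with
\[
D_1\equiv\nu^m\pmod I,\qquad D_1B\subset B_1+\dots+B_r.
\]
By Lemma \ref{cft}, $\nu D_1\sum_jb(z_{ij})$ lies in $\sum_jIB_j$, so it equals $\sum_jb(y_{ij})$ for some $y_{ij}\in I\cdot\T[G_j]$. Put $z'_{ij}=\nu D_1z_{ij}-y_{ij}$. Then
\begin{equation}\label{relation}
\sum_{j=1}^rb(z'_{ij})=0\qquad(1\le i\le r).
\end{equation}
As $\delta_j$ takes values in $I$, we have $\delta_j(z'_{ij})\equiv\nu^{m+1}\delta_j(z_{ij})\pmod{I^2}$, and so
\[
D_2:=\det\big(\delta_j(z'_{ij})\big)\equiv\nu^{(m+1)r}\det\big(\delta_j(z_{ij})\big)\pmod{I^{r+1}}.
\]
Lastly, for each nontrivial narrow ray class character $\psi$ modulo $\fN$, fix $\sigma_\psi\in G_F$, independent of $n$, with $\psi(\sigma_\psi)\neq1$. Put
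\[
D_3=\prod_{\psi\neq1}\big(2a(\sigma_\psi)-2\psi(\sigma_\psi)\big)\in\T.
\]
By \eqref{diag}, $D=D_1D_2D_3$ satisfies the required congruence with
\[
C=\nu^{m+(m+1)r}\prod_{\psi\neq1}(2-2\psi(\sigma_\psi)).
\]

Now suppose that $\theta(D)\neq0$. Project everything to the factor $E'$ of $K$ indexed by $\theta$, so that $D_1$, $D_2$ and $D_3$ become nonzero elements of a field. Let the column vector $(v_j,v_j')^{\mathsf T}$ span the $G_j$-stable line of Proposition \ref{galois}(b). For $\sigma\in G_j$, the second column of $\rho(\sigma)-\eta_{\fp_j}(\sigma)$ lies in this line. By linearity there are $A_{ij}\in E'$ with
\[
b(z'_{ij})=A_{ij}v_j,\qquad\delta_j(z'_{ij})=2A_{ij}v'_j.
\]
Since $D_2\neq0$, the matrix $(A_{ij})$ is invertible, and \eqref{relation} forces $v_1=\dots=v_r=0$. Hence $b$ vanishes on every $G_j$, and $a|_{G_1}=\eta_{\fp_1}$ is unramified.

Since $D_1\neq0$ and $D_1B\subset\sum_jB_j$, the function $b$ vanishes on all of $G_F$. So $\rho_\theta$ is reducible, and $a$ is one of the two characters $\psi$ and $\psi^{-1}\chi\varepsilon^t$ of Proposition \ref{galois}(c). The second is infinitely ramified at $\fp_1$, so $a=\psi$. Since $D_3\neq0$, we have $\psi=1$, that is, $\theta=\Eis$.
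\end{proof}

\emph{Remark.} When $\fp$ is the only prime above $p$, the series $E_k(\chi,1)$ also contributes to $\T$. Subtracting it to obtain a cusp form is what brings the $L$-function of $\chi^{-1}$ into \cite{DDP,Ve,DKV}. On this series $d=\chi$ and $\eta_\fp=1$, so $\delta_1$ vanishes and $D$ kills it automatically.

\section{Comparing constant terms}

Fix a nonzero $\mu\in\cO$ such that the constant terms of $\mu E_{1,R_0}$ lie in $\cO$, and put
\[
f=\mu E_{1,R_0}V^{p^n}\in M.
\]
Since $V^{p^n}\equiv1\pmod{p^n}$, the $q$-expansions of $f$ and $\mu E_{1,R_0}$ agree modulo $p^n$.

\subsection{The two determinants}

\begin{lma}\label{two}
The operator $D$ of Theorem \ref{op} satisfies
\begin{enumerate}
\item[(a)] $\Eis(D)\equiv C(2t)^r\det(-\ell_j(u_i))\pmod{p^{n(r+1)}}$;
\item[(b)] $c(\fm,Df)\equiv\mu C(-2h)^r\,c(\fm,E_{k,S})\pmod{p^n}$ for all nonzero integral ideals $\fm$.
\end{enumerate}
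\end{lma}

\begin{proof}
(a) In the factor indexed by $\Eis$ we have $d=\chi\varepsilon^t$ and $\eta_{\fp_j}=1$, so $\delta_j=2(\varepsilon^t-1)$. By \eqref{exp} and \eqref{local},
\[
\Eis(\delta_j(z_{ij}))\equiv-2t\,\ell_j(u_i)\pmod{p^{2n}}.
\]
Take determinants, and use $\Eis(I^{r+1})\subset p^{n(r+1)}\cO$.

(b) Let a bar denote the collection of nonconstant coefficients of a form, reduced modulo $p^n$. By \eqref{hecke}, $\widetilde\T$ acts on $\overline M$. It does so by the weight one formulas, since $\Nm\fl^{\,t}\equiv1\pmod{p^n}$. By Section 2.2, the element $\bar f=\mu\overline E_{1,R_0}$ is therefore killed by
\[
p^n,\qquad T_\fl-1-\chi(\fl),\qquad U_\fq-1\quad(\fq\mid p,\ \fq\in R_0),\qquad(U_{\fp_j}-1)^2.
\]
So $\widetilde\T$ acts on $\bar f$ through its local factor $\T$, and both $J$ and $I^{r+1}$ kill $\bar f$.

By \eqref{diag} and \eqref{local}, $\delta_j(\sigma_{ij\gamma})$ acts on $\T\bar f$ as
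\[
2-2U_{\fp_j}^{\,o_j(\gamma\pi_i)}=-2\,o_j(\gamma\pi_i)(U_{\fp_j}-1).
\]
Thus $\delta_j(z_{ij})$ acts as $-2\,o_j(u_i)(U_{\fp_j}-1)$. Using \eqref{jordan}, we obtain
\[
D\bar f=C(-2)^r\det(o_j(u_i))\prod_{j=1}^r(U_{\fp_j}-1)\,\bar f=\mu C(-2h)^r\,\overline E_{1,S}.
\]
Finally, $\overline E_{1,S}=\overline E_{k,S}$ by \eqref{eis}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{op} and Lemma \ref{ss}, we can write $Df$ as a finite sum
\[
Df=\sum_\fa x_\fa\,E_{k,S}|\fa .
\]
Then $c(\fm,Df)=\sum_{\fa\mid\fm}x_\fa\,c(\fm/\fa,E_{k,S})$, and $c((1),E_{k,S})=1$. Lemma \ref{two}(b) and induction on $\Nm\fm$ show that the $x_\fa$ lie in $\cO$, with $x_{(1)}\equiv\mu C(-2h)^r$ and $x_\fa\equiv0$ for $\fa\neq(1)$, modulo $p^n$.

Now apply $c_0$. By \eqref{const} we have $c_0(Df)=\Eis(D)c_0(f)$. By \eqref{const}, \eqref{eis} and \eqref{interp} we have $c_0(E_{k,S}|\fa)=L_{p,S}(\chi\omega,-t)$. Hence
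\begin{equation}\label{key}
\Big(\sum_\fa x_\fa\Big)\,L_{p,S}(\chi\omega,-t)=\Eis(D)\,c_0(f).
\end{equation}
Let $n\to\infty$, so that $t=wp^n\to0$ in $\Zp$. The nonzero constants $\mu$ and $C$ do not depend on $n$, and
\[
\sum_\fa x_\fa\to\mu C(-2h)^r,\qquad\frac{\Eis(D)}{t^r}\to C(2h)^r\mathscr L_{alg}(\chi),\qquad c_0(f)\to\mu L_{R_0}(\chi,0),
\]
the second limit by Lemma \ref{two}(a). So \eqref{key} gives
\[
\lim_{n\to\infty}\frac{L_{p,S}(\chi\omega,-t)}{(-t)^r}=\mathscr L_{alg}(\chi)\,L_{R_0}(\chi,0).
\]
Near $s=0$ the function $L_{p,S}(\chi\omega,s)$ is a convergent power series. Because the limit is finite, its coefficients in degrees below $r$ vanish, and the limit is the coefficient of $s^r$. This is \eqref{expansion}. \qed

\end{document}
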